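\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{result}{Result}
\newtheorem{problem}{Problem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}[lemma]{Remark}

\DeclareMathOperator*{\E}{\mathbb{E}}
\newcommand{\OMC}{\mathbf{OMC}}
\newcommand{\Sym}{\mathcal{S}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\acc}{\mathrm{acc}}
\newcommand{\hit}{\mathrm{hit}}
\newcommand{\dist}{\mathrm{dist}}

\title{A Short Proof of the Multi-Round Lower Bound\\ for Gap Cycle Counting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Alice and Bob each hold a perfect matching on $n$ vertices and must tell whether
the two together form one Hamiltonian cycle or $n/k$ cycles of length $k$. Assadi,
Kol, Saxena, and Yu [FOCS 2020] showed that, for odd $n/k$, doing so in $r$ rounds
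takes $2^{-O(r)}(n/k)^{1-O(k^{-1/r})}$ bits. Their proof combines a long
one-round analysis with round elimination on recursively nested graphs.

We give a short, self-contained proof. A commutator reduces the problem to
guessing the XOR of several pointer chasing instances, and one moment inequality,
applied once per round, shows that this XOR is hard to guess.

The same proof gives the stronger bound $\Omega(r^{-2}(n/k)^{1-200r/k})$. For
fixed $k$, this exponent is optimal up to the constant $200$.
\end{abstract}

\section{Introduction}

In gap cycle counting, the input is a disjoint union of cycles, and the task is to
decide whether the cycles are short or long. Lower bounds for this task lie behind
many space lower bounds for estimating graph parameters in a stream. This paper
simplifies the proof of the multi-round bound.

\subsection{Background and Motivation}

Verbin and Yu~\cite{VY11} introduced the problem and proved that one-way protocols
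need $n^{1-O(1/k)}$ bits to tell $k$-cycles from $2k$-cycles. Assadi, Kol, Saxena,
and Yu~\cite{AKSY20} gave the first bound for several rounds. They bound the
$\ell_2$-norm of a pointer after one message, using an inclusion--exclusion
identity and several entropy lemmas, and then eliminate rounds one at a time.
Each eliminated round multiplies the number of layers in the graph, which is why
their exponent involves $k^{-1/r}$.

Assadi and N~\cite{AN21} later proved an $n^{1-O(p/k)}$ space bound for $p$-pass
algorithms through a streaming XOR lemma. They note that the XOR lemma of
Yu~\cite{Yu22} carries their argument over to two-party protocols. Their graphs,
however, contain ``noise'' in the form of $\Theta(n/k)$ extra paths, so their
result does not imply that of~\cite{AKSY20}. For the noise-free problem we know of
no proof other than the original one.

\subsection{Our Contributions}

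\begin{problem}[One-or-Many Cycles~\cite{AKSY20}]
Let $k\ge4$ be even and let $n$ be a multiple of $k$. In $\OMC_{n,k}$, Alice and
Bob hold disjoint perfect matchings whose union is a bipartite graph on $n$
vertices. The union is promised to be a Hamiltonian cycle (\emph{Yes}) or $n/k$
disjoint $k$-cycles (\emph{No}), and the players must say which.
\end{problem}

\begin{result}\label{res:main}
If $n/k$ is odd, every randomized $r$-round protocol for $\OMC_{n,k}$ communicates
$\Omega(r^{-2}(n/k)^{1-200r/k})$ bits, even if it only succeeds with probability
$1/2+(k/n)^2$.
\end{result}

This implies the main theorem of~\cite{AKSY20} (Theorem~2 there) with all its
parameters; see Theorem~\ref{thm:omc}. It also raises the number of rounds needed
for $n^{o(1)}$ communication from $\Omega(\log k)$ to $\Omega(k)$. The sampling
algorithm of~\cite{AN21} finds a $k$-cycle in $p$ passes and about $n^{1-p/k}$
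space, so for fixed $k$ only the constant in the exponent can be improved.

The whole proof is in Sections~\ref{sec:prelim}--\ref{sec:multi} and quotes no
earlier lower bound. Appendix~\ref{app:fmt} also recovers the technical theorem
on nested graphs (Theorem~1 of~\cite{AKSY20}), which our proof does not need.

\subsection{Our Techniques}

The proof consists of a reduction and a potential function argument. Both borrow
from earlier work.

The reduction views the graph as an interleaved product of permutations, as
in~\cite{AKSY20}; such products over general groups are studied in~\cite{GV19}.
Passing to a low-advantage pointer problem by a hybrid argument also comes
from~\cite{AKSY20}. Embedding an XOR of short pointer chasing instances is the
idea of~\cite{AN21}, and our ``walk, flip, walk back'' blocks are like those
of~\cite{AS23}. We add a commutator, in the style of Barrington~\cite{Bar89},
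which together with the random self-reduction of Babai and
Kilian~\cite{Bab87,Kil88} removes the need for noise.

The main new step is a direct proof of the XOR bound, with no general XOR lemma.
We announce one pointer per round in each chain, following Nisan and
Wigderson~\cite{NW93}. We pay for the messages by taking a high moment, which is
the multi-instance method used against preprocessing attacks~\cite{IK10,CGLQ20}.
Our potential is chosen so that this method can be iterated. The lists in its
definition resemble the fixed sets in the recent short proofs for a single
pointer~\cite{MYZ25,Vio25}. Exponential measures of information, similar to our
$D_t$, appear in~\cite{Yu22,Zha26}.

\section{Technical Overview}

This section is informal, and the proofs do not depend on it.

\paragraph{From cycles to one bit.}
Let $m=n/k$. A sequence of $k$ permutations of $[m]$ describes a graph with $k$
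layers arranged in a circle. The graph is a No instance if their product is the
identity, and a Yes instance if it is an $m$-cycle. These two products differ by
at most $m$ three-cycles, so it is enough to hide one three-cycle up to advantage
about $m^{-3}$. We encode a hard bit $z$ as a product $W$ that swaps two given
points exactly when $z=-1$. The product $W$ also moves other points, and a
commutator with a transposition cancels those moves.

\paragraph{A hard bit.}
The bit $z$ is the XOR of the answers to $c\approx k/r$ pointer chasing instances
on $N\approx m/2$ points, each one step too long for $r$ rounds. A player with $C$
bits can gamble by describing a table on about $C$ points. With probability about
$C/N$ the pointer lands there and that instance gains a step. Our potential is
multiplied by $\lambda\approx N/C$ for each such win, so gambling barely raises
its expectation. Guessing $z$ needs a win in every instance, so the advantage
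should be $\lambda^{-\Omega(c)}$.

To handle arbitrary messages, we take a $q$-th moment with $q\ge C$. This makes
the conditioning on $C$ bits nearly free and replaces the current pointers by $q$
independent samples of them. A uniform table is then unpredictable except at
repeated samples, and the potential itself bounds the contribution of the repeats.

\section{Preliminaries and Problem Definition}\label{sec:prelim}

\subsection{Notation}

We write $\Sym_m$ for the permutations of $[m]$ and multiply from left to right,
so $\sigma\tau$ applies $\sigma$ first. The distribution of a random variable $y$
is $\dist(y)$. If $y$ takes values in a finite set $\Omega$, its \emph{density} is
$|\Omega|\cdot\max_\omega\Pr[y=\omega]$.

In an $r$-round protocol, Alice is the \emph{speaker} in odd rounds and Bob in
even rounds; the other player is the \emph{listener}. The listener of round $r$
produces the output. Public randomness is allowed, and the \emph{cost} $C$ is the
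worst-case number of bits exchanged. We use two standard properties of
deterministic protocols. The first $t$ messages take at most $2^C$ values, and
independent inputs remain independent when conditioned on those messages (the
rectangle property).

\subsection{Product Testing and XOR Pointer Chasing}

\begin{problem}[Product Testing]
The input is a \emph{word} $w=(w_1,\dots,w_k)\in\Sym_m^k$. Bob holds the letters
in odd positions and Alice those in even positions. Let $\W_g$ be the uniform
distribution on words with $w_1\cdots w_k=g$. For a given protocol, $\acc(g)$ is
the probability that it accepts $w\sim\W_g$.
\end{problem}

For $u\in[N]^c$, $a\in\Sym_N^c$, and $x\in(\{\pm1\}^N)^c$, write
\[
a(u)=(a_1(u_1),\dots,a_c(u_c)),\qquad x(u)=\prod_{j=1}^c x_j(u_j).
\]

\begin{problem}[XOR Pointer Chasing]
The input consists of independent uniform \emph{tables}
$a^1,\dots,a^r\in\Sym_N^c$ and $a^{r+1}=x\in(\{\pm1\}^N)^c$. Bob holds $a^t$ for
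odd $t$ and Alice for even $t$. Set $u^0=(1,\dots,1)$ and $u^t=a^t(u^{t-1})$ for
$t\in[r]$. The goal is to guess the sign $z=x(u^r)$.
\end{problem}

Thus in round $t$ the listener holds $a^t$ and the speaker holds $a^{t+1}$.

\subsection{Main Result}

\begin{theorem}\label{thm:product}
Let $m\ge3$, $c,r\ge1$, and $k\ge4c(r+1)$ be integers, and let $g,h\in\Sym_m$ have
the same parity. Every $r$-round protocol of cost $C$ for Product Testing satisfies
\[
|\acc(g)-\acc(h)|\le m\cdot\left(\frac{120r^2C}{m}\right)^{c/4}.
\]
\end{theorem}

We derive the theorem from the following lemma, which is proved in
Sections~\ref{sec:step} and~\ref{sec:multi}.

\begin{lemma}\label{lem:xor}
If an $r$-round protocol of cost $C$ for XOR Pointer Chasing outputs
$o\in\{\pm1\}$, then $|\E[oz]|\le(30r^2C/N)^{c/4}$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:product} (assuming Lemma~\ref{lem:xor})]
Let $N=\lfloor(m-1)/2\rfloor\ge m/4$. The even permutation $g^{-1}h$ is a product
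of at most $m$ three-cycles. By the triangle inequality, it suffices to show that
\begin{equation}\label{eq:three}
|\acc(g\tau)-\acc(g)|\le(30r^2C/N)^{c/4}
\end{equation}
for every $g\in\Sym_m$ and every three-cycle $\tau$.

Name $2N+1$ of the points by $*$ and the pairs $(v,s)\in[N]\times\{\pm1\}$, in
such a way that $\tau$ is $*\mapsto(1,-1)\mapsto(1,1)\mapsto *$. Given an instance
of XOR Pointer Chasing, define permutations
\[
\hat a^t_j:(v,s)\mapsto(a^t_j(v),s),\qquad \hat x_j:(v,s)\mapsto(v,s\cdot x_j(v)),
\]
which fix all other points. For $j\in[c]$, form the block
\[
B_j=\big(\hat a^1_j,\dots,\hat a^r_j,\ \hat x_j,\
(\hat a^r_j)^{-1},\dots,(\hat a^1_j)^{-1}\big).
\]
The product of $B_j$ changes only signs, and it sends $(1,s)$ to
$(1,s\cdot x_j(u^r_j))$. Hence the product $W$ of $B_1,\dots,B_c$ is its own
inverse, fixes $*$, and sends $(1,1)$ to $(1,z)$. Let $\theta$ be the
transposition of $*$ and $(1,1)$. Then $W\theta W$ is the transposition of $*$ and
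$(1,z)$, so
\[
W\theta W\theta=\begin{cases}\id&\text{if }z=1,\\ \tau&\text{if }z=-1.\end{cases}
\]

Write down the sequence $(B_1,\id,B_2,\id,\dots,B_c,\theta)$ twice, for a total of
$4c(r+1)$ letters. Pad it with identities to length $k$, and multiply its first
letter by $g$ on the left. The resulting word $w$ has product $g$ if $z=1$ and
$g\tau$ if $z=-1$. A letter that depends on $a^t$ sits in a position of the same
parity as $t$, so each player knows their own letters.

Next the players publicly draw independent uniform
$\rho_1,\dots,\rho_{k-1}\in\Sym_m$, set $\rho_0=\rho_k=\id$, and replace each
$w_i$ by $\rho_{i-1}^{-1}w_i\rho_i$. This preserves the product and makes the
first $k-1$ letters independent and uniform. The new word is therefore
distributed as $\W_g$ if $z=1$ and as $\W_{g\tau}$ if $z=-1$. The players run the
given protocol on it, and output $o=-1$ if it accepts and $o=1$ otherwise. Since
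$z$ is uniform, $\E[oz]=\acc(g\tau)-\acc(g)$, and Lemma~\ref{lem:xor}
gives~\eqref{eq:three}.
\end{proof}

\subsection{The Proof of Result~\ref{res:main}}

\begin{theorem}\label{thm:omc}
Let $k\ge4$ be even, let $m=n/k$ be odd, and let $r\ge1$. If an $r$-round protocol
of cost $C$ solves $\OMC_{n,k}$ with probability at least $1/2+m^{-2}$, then
\[
C\ge\frac{m^{1-200r/k}}{120r^2}\qquad\text{and}\qquad
C\ge2^{-7r}\,m^{1-10^4k^{-1/r}}.
\]
\end{theorem}

The second bound is the one stated in~\cite[Theorem~2]{AKSY20}.

\begin{proof}
The hypothesis forces $m\ge3$. Turn a word $w$ into a graph on
$\mathbb{Z}_k\times[m]$ by joining $(i-1,v)$ to $(i,w_i(v))$ for all $i\in[k]$ and
$v\in[m]$. The graph is bipartite, and the odd and even letters give disjoint
perfect matchings. A cycle of length $\ell$ in $w_1\cdots w_k$ becomes a cycle of
length $k\ell$ in the graph. So for an $m$-cycle $h$, the protocol achieves
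$\acc(h)-\acc(\id)\ge2m^{-2}$. Note that $h$ is even because $m$ is odd.

Each player's letters are uniform whatever the product is, so $C\ge1$. This proves
the first bound when $k<8r$. Otherwise, apply Theorem~\ref{thm:product} with
$c=\lfloor k/(8r)\rfloor\ge k/(16r)$ to get $m^{-3}\le(120r^2C/m)^{c/4}$. Thus
$120r^2C\ge m^{1-12/c}\ge m^{1-200r/k}$.

If $k^{1/r}<2$, the second bound follows from $C\ge1$. Otherwise
$k^{1-1/r}\ge2^{r-1}\ge r$, that is, $r/k\le k^{-1/r}$. The second bound then
follows from the first, since $120r^2\le2^{7r}$.
\end{proof}

\section{Bounds for One Step}\label{sec:step}

We begin the proof of Lemma~\ref{lem:xor}. If $C=0$, the player who outputs knows
nothing about $x$, and $\E[oz]=0$. So let $C\ge1$ and set
\[
q=2rC,\qquad \lambda=\frac{N}{rq},\qquad \kappa=\Big(1+\frac1r\Big)^c.
\]
We may assume $\lambda>1$, since otherwise the claimed bound exceeds $1$. Then
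$q<N$, and $(\lambda-1)q=N/r-q\le(N-q)/r$ gives
\begin{equation}\label{eq:fresh}
1+(\lambda-1)\frac{q}{N-q}\le1+\frac1r.
\end{equation}

\paragraph{The potential.}
A \emph{list} is a tuple $L=(L_1,\dots,L_c)$ of subsets of $[N]$, each of size at
most $q$. For $u\in[N]^c$, let $\hit(u,L)$ be the number of $j$ with $u_j\in L_j$.
The potential of a distribution $\mu$ on $[N]^c$ is
\[
\Phi(\mu)=\max_L\ \E_{u\sim\mu}\lambda^{\hit(u,L)}.
\]
By~\eqref{eq:fresh}, the uniform distribution has potential at most $\kappa$.

Given $v^1,\dots,v^q\in[N]^c$, call a pair $(i,j)$ a \emph{repeat} if
$v^i_j\in\{v^1_j,\dots,v^{i-1}_j\}$, and let $R=R(v^1,\dots,v^q)$ be the number of
repeats.

\begin{lemma}[Moment inequality]\label{lem:moment}
Let $\Omega$ be finite, $f:\Omega\times[N]^c\to\mathbb{R}$, and $\gamma>0$. Suppose
that for all $v^1,\dots,v^q\in[N]^c$ and uniform $\omega\in\Omega$,
\[
\E_\omega\prod_{i=1}^qf(\omega,v^i)\le\gamma^q\lambda^{R}.
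\]
Then for every random $y\in\Omega$ of density $D$ and every distribution $\mu$ on
$[N]^c$,
\[
\E_y\E_{u\sim\mu}f(y,u)\le D^{1/q}\,\gamma\,\Phi(\mu).
\]
\end{lemma}

\begin{proof}
Draw $v^1,\dots,v^q$ independently from $\mu$. The number of repeats in $v^i$ is
$\hit(v^i,L)$ for the list $L$ formed by the earlier samples. Conditioning on the
samples one at a time therefore gives $\E\lambda^R\le\Phi(\mu)^q$. Let
$F(\omega)=\E_{u\sim\mu}f(\omega,u)$. Since $q$ is even,
\[
\big(\E_yF(y)\big)^q\le\E_yF(y)^q\le D\E_\omega F(\omega)^q
=D\E_{v^1,\dots,v^q}\E_\omega\prod_{i=1}^qf(\omega,v^i)
\le D\gamma^q\Phi(\mu)^q.\qedhere
\]
\end{proof}

We apply this inequality to each of the two kinds of table. Below, $\dist(a(u))$
is taken over $a$ with $u$ fixed.

\begin{lemma}\label{lem:step}
Let $\mu$ be a distribution on $[N]^c$.
\begin{enumerate}
\item[(i)] If a random $a\in\Sym_N^c$ has density $D$, then
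$\E_{u\sim\mu}\Phi\big(\dist(a(u))\big)\le D^{1/q}\kappa\,\Phi(\mu)$.
\item[(ii)] If a random $x\in(\{\pm1\}^N)^c$ has density $D$, then
$\E_{u\sim\mu}\big|\E_xx(u)\big|\le D^{1/q}\lambda^{-c/2}\,\Phi(\mu)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In each part we write the left side as $\E_y\E_uf(y,u)$ and check the hypothesis
of Lemma~\ref{lem:moment}.

(i) Let $L(u)$ be a list attaining $\Phi(\dist(a(u)))$, and put
$f(\omega,u)=\lambda^{\hit(\omega(u),L(u))}$. The product $\prod_if(\omega,v^i)$
has one factor for each pair $(i,j)$, equal to $\lambda$ if
$\omega_j(v^i_j)\in L_j(v^i)$ and to $1$ otherwise. Bound the factors of the
repeats by $\lambda$. For the other pairs, reveal the values $\omega_j(v^i_j)$ one
at a time. Given the earlier ones, each is uniform over at least $N-q$ points, so
by~\eqref{eq:fresh} its factor has conditional expectation at most $1+1/r$. There
are at most $cq$ such pairs, so the hypothesis holds with $\gamma=\kappa$.

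(ii) Let $\varepsilon(u)\in\{\pm1\}$ be the sign of $\E_xx(u)$, and put
$f(\omega,u)=\varepsilon(u)\,\omega(u)$. The expectation of $\prod_if(\omega,v^i)$
is $0$ unless, for every $j$, each value occurs an even number of times among
$v^1_j,\dots,v^q_j$. In that case the expectation is $\pm1$ and $R\ge cq/2$.
Either way it is at most $\lambda^{R-cq/2}$, so the hypothesis holds with
$\gamma=\lambda^{-c/2}$.
\end{proof}

\section{Lower Bound for Multiple Rounds (Lemma~\ref{lem:xor})}\label{sec:multi}

\begin{proof}[Proof of Lemma~\ref{lem:xor}]
By averaging, we may take the protocol to be deterministic, with messages
$M_1,\dots,M_r$. For $t<r$, let the speaker of round $t+1$ also announce $u^t$.
This is possible because that player holds $a^t$, and $u^{t-1}$ is already known.
The transcript after $t$ rounds becomes
\[
T_t=(M_1,\dots,M_t,\ u^1,\dots,u^{t-1}).
\]
Given $T_t$, the pointers $u^t$ are a function of the input of the listener of
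round $t$, while $a^{t+1}$ belongs to the speaker, and these two inputs are
independent. Define the following functions of $T_t$:
\[
\mu_t=\dist(u^t\mid T_t),\qquad
D_t=\text{the density of $a^{t+1}$ given $T_t$},\qquad
\Lambda_t=(D_1\cdots D_t)^{1/q},
\]
with $\Lambda_0=1$.

\paragraph{The densities are small.}
The pointers $u^1,\dots,u^{t-1}$ are independent of $a^{t+1}$. By Bayes' rule,
\[
\E D_t=\sum_T\max_\omega\Pr[T_t=T\mid a^{t+1}=\omega]
\le\sum_{M_1,\dots,M_t}\ \sum_{\bar u}\Pr[(u^1,\dots,u^{t-1})=\bar u]\le2^C.
\]
As $r/q\le1$, the AM--GM inequality and Jensen's inequality give
\begin{equation}\label{eq:density}
\E\Lambda_r\le\E\Big(\frac{D_1+\dots+D_r}{r}\Big)^{r/q}\le2^{Cr/q}=\sqrt2.
\end{equation}

\paragraph{The potential grows slowly.}
Fix $t<r$ and $T_t$. The next announcement $(M_{t+1},u^t)$ is a function of the
input of the listener of round $t$, so conditioning on it does not change the
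distribution of $a^{t+1}$. Hence, when $u^t=u$, we have
$\mu_{t+1}=\dist(a^{t+1}(u)\mid T_t)$. Lemma~\ref{lem:step}(i) now gives
\[
\E[\Phi(\mu_{t+1})\mid T_t]\le D_t^{1/q}\kappa\,\Phi(\mu_t).
\]
Dividing by $\Lambda_t$ and taking expectations, we get
$\E[\Phi(\mu_{t+1})/\Lambda_t]\le\kappa\E[\Phi(\mu_t)/\Lambda_{t-1}]$. The
distribution $\mu_1$ is uniform, because Alice speaks first and Bob holds $a^1$.
Therefore
\begin{equation}\label{eq:potential}
\E[\Phi(\mu_r)/\Lambda_{r-1}]\le\kappa^r\le e^c.
\end{equation}

\paragraph{The output.}
Given $T_r$, the pair $(o,u^r)$ is a function of the last listener's input and is
thus independent of $x$. By Lemma~\ref{lem:step}(ii),
\[
\beta:=\big|\E[oz\mid T_r]\big|\le\E_{u\sim\mu_r}\big|\E[x(u)\mid T_r]\big|
\le D_r^{1/q}\lambda^{-c/2}\,\Phi(\mu_r).
\]
With~\eqref{eq:potential}, this gives $\E[\beta/\Lambda_r]\le e^c\lambda^{-c/2}$.
Finally, using $\beta\le1$, Cauchy--Schwarz, and~\eqref{eq:density},
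\[
|\E[oz]|\le\E\sqrt\beta\le\big(\E[\beta/\Lambda_r]\cdot\E\Lambda_r\big)^{1/2}
\le\Big(\frac{2e^2}{\lambda}\Big)^{c/4}\le\Big(\frac{30r^2C}{N}\Big)^{c/4}.
\qedhere
\]
\end{proof}

\section{Streaming Lower Bounds and Remarks}

The players can simulate a $p$-pass algorithm with $s$ bits of memory in $2p-1$
rounds of $s$ bits each. By Theorem~\ref{thm:omc}, for even $k\ge4$ and odd
$n/k\ge3$, an algorithm that tells a Hamiltonian cycle from a union of $k$-cycles
with probability $2/3$ needs
\[
s=\Omega\big(p^{-3}(n/k)^{1-400p/k}\big).
\]

\begin{remark}
The proof of Theorem~\ref{thm:omc} uses only that $h$ is even. If $4$ divides
$n/k$, we may take $h$ to be a product of $m/2$ disjoint transpositions. This
gives the same bounds for the original problem of~\cite{VY11}, $k$-cycles versus
$2k$-cycles.
\end{remark}

\begin{remark}
The parity condition cannot be dropped. If $g$ and $h$ have different parities,
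Alice distinguishes them by sending the sign of the product of her letters, as
observed in~\cite{AKSY20}.
\end{remark}

\appendix
\section{Final-Matching Testing}\label{app:fmt}

We show that Theorem~1 of~\cite{AKSY20} also follows from
Theorem~\ref{thm:product}.

A \emph{layered graph} has layers $V_0,\dots,V_\ell$ of sizes $n_0,\dots,n_\ell$,
with a matching of size $\min(n_{i-1},n_i)$ between $V_{i-1}$ and $V_i$. Bob holds
the matchings with odd $i$ and Alice those with even $i$. The graph is \emph{nice}
if, for all $i<i'$, exactly $\min(n_i,\dots,n_{i'})$ vertices of $V_i$ are
connected to $V_{i'}$. The nested block graphs in that theorem are the nice graphs
for a particular sequence of layer sizes with parameters $m,c,r$. All we need
about this sequence is that
\begin{equation}\label{eq:sizes}
\ell=(2c)^r,\qquad n_0=n_\ell=m,\qquad
n_i\ge m+\lfloor m/r\rfloor\ \text{ for }0<i<\ell.
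\end{equation}
The paths from $V_0$ to $V_\ell$ define a permutation in $\Sym_m$, the \emph{final
matching}. Let $\mathcal{D}^{\mathsf Z}$ be the uniform distribution on nice
graphs with final matching $\mathsf Z$.

\begin{theorem}
Assume~\eqref{eq:sizes} and let $\mathsf Y,\mathsf N\in\Sym_m$. For every
$r$-round protocol of cost $C\le2^{-7r}m^{1-200/c}$, the output distributions
under $\mathcal{D}^{\mathsf Y}$ and $\mathcal{D}^{\mathsf N}$ are within total
variation distance $m^{-3}$.
\end{theorem}

\begin{proof}
Total variation distance is attained by a Boolean test, so we may assume that the
protocol accepts or rejects. Relabeling $V_0$ changes the final matching
arbitrarily without affecting Alice's edges, and relabeling $V_\ell$ does the same
for Bob. So the distance is $0$ if $C=0$. If $C\ge1$, then $c>200$ and
$m\ge2^{7r}$, and every inner layer has at least $m+2$ vertices.

Extend $\mathsf Y$ and $\mathsf N$ to even permutations $g,h\in\Sym_{m+2}$,
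swapping the last two points if necessary. Let $w\in\Sym_{m+2}^\ell$ have product
$g$ or $h$, and identify $V_i$ with $[n_i]$. Join $v\in V_{i-1}$ to
$w_i(v)\in V_i$ if $v\le m+2$, and to $v\in V_i$ if $v>m+2$, whenever that vertex
exists. The resulting graph is nice, and its final matching is $\mathsf Y$ or
$\mathsf N$, respectively. The players then relabel each inner layer by an
independent, uniform, public permutation.

This produces a sample from $\mathcal{D}^{\mathsf Y}$ or $\mathcal{D}^{\mathsf N}$,
because any two nice graphs with the same final matching differ by a relabeling of
the inner layers. Indeed, a layered graph is a disjoint union of paths. Niceness
fixes the number of paths covering each interval of layers, and hence the number
with each given first and last layer. The paths meeting $V_0$ or $V_\ell$ are the
$m$ complete ones, and their ends are paired by the final matching.

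Apply Theorem~\ref{thm:product} over $\Sym_{m+2}$, with $k=\ell$ and with
$c'=\lfloor c/4\rfloor\ge c/5$ in place of $c$. This is allowed since
$4c'(r+1)\le c\,2^r\le\ell$. As $120r^2C/(m+2)\le m^{-200/c}$, the distance is at
most $(m+2)\,m^{-50c'/c}\le(m+2)\,m^{-10}\le m^{-3}$.
\end{proof}

\end{document}
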